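\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\M}{\mathfrak M}
\newcommand{\E}{\mathop{\mathbb E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{The large sieve and thin sets on hypersurfaces in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the arithmetic large sieve, in its full range, on hypersurfaces in many variables, and deduce the Cohen--Serre bound for integral points in thin sets with its sharp exponent. For rational points on smooth hypersurfaces of fixed degree in $\PP^{n-1}$ we go beyond the square-root saving and obtain $B^{1-O(1/n)}$, where $B$ would be best possible.
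\end{abstract}
\maketitle

\section{Introduction}
Cohen \cite{Co} and Serre \cite[Chapter 13]{Se1} made Hilbert's irreducibility theorem quantitative by means of the large sieve: a thin set contains a proportion $O(B^{-1/2}(\log B)^\gamma)$ of the integer points in a box of side $B$. The exponent $1/2$ is sharp in affine space. In projective space Serre asked for the exponent $1$; see \cite{Sa, BCSSV} and the survey \cite{BPW2}. Much less is known when the ambient space is replaced by another variety. This article treats hypersurfaces.

Let $F\in\Z[x_1,\dots,x_n]$ have degree $d\ge2$ and nonsingular leading form $F_0$, and let $X\subset\mathbb A^n$ be defined by $F=0$. If $F=F_0$, let $V\subset\PP^{n-1}$ be the associated projective hypersurface. We write $|x|$ for the maximum norm and put
\begin{equation}
\sigma=\frac{n}{(d-1)2^d}.
\end{equation}
Birch's theorem \cite{Bi} applies when $\sigma>1$. In the absence of local obstructions it shows that the number of points of height at most $B$ has order $B^{n-d}$. A set of rational points on a geometrically integral variety $W$ is \emph{thin} if it lies in a finite union of proper closed subsets and of sets $\pi(Y(\Q))$, where $Y$ is geometrically integral and $\pi:Y\to W$ is dominant and generically finite of degree at least $2$. Given numbers $0\le\omega_p<1$, set
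\begin{equation}
L(Q)=\sum_{q\le Q}\mu^2(q)\prod_{p\mid q}\frac{\omega_p}{1-\omega_p}.
\end{equation}

Browning and Loughran proved that thin sets have density zero on a wide class of varieties, including smooth hypersurfaces in Birch's range. For quadrics they obtained the following.

\begin{theorem}[{\cite[Theorems 1.7 and 1.8]{BL}}]\label{thm:BL}
Let $F=F_0$, $d=2$ and $n\ge5$. A set of points of $V(\Q)$ of height at most $B$ which omits a proportion $\omega_p$ of $V(\F_p)$ for each $p$ has size
\begin{equation}\label{eq:BL}
\ll B^{n-2}L(Q)^{-1}+Q^{n+2+\varepsilon}B^{n/2+\varepsilon}
\end{equation}
for every $Q\ge1$. A thin subset of $V(\Q)$ has $O(B^{n-2-\delta})$ points of height at most $B$, for any $\delta<\frac12-\frac7{2(n+3)}$.
\end{theorem}

They expected similar results in higher degree. The second term in \eqref{eq:BL} rules out the choice $Q=B^{1/2}$ which is available in $\Z^n$. Two questions therefore remain, even for quadrics: whether the full large sieve holds on $X$, and whether the saving on $V$ can exceed $1/2$. We answer both positively, in every degree, when $n$ is large.

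\begin{theorem}\label{thm:sieve}
Suppose $\sigma\ge100$. Let $A\subset X(\Z)\cap[-B,B]^n$, and suppose that for each prime $p$ the image of $A$ in $X(\F_p)$ has at most $(1-\omega_p)|X(\F_p)|$ elements, where $0\le\omega_p\le1-p^{-2}$. Then
\begin{equation}
|A|\ll\frac{B^{n-d}}{L(B^{1/2})}.
\end{equation}
The implied constant depends only on $F-F(0)$.
\end{theorem}

The uniformity in $F(0)$ means that lattice points on large spheres are included.

\begin{cor}\label{cor:affine}
Suppose $\sigma\ge100$ and let $\Upsilon\subset X(\Q)$ be thin. There is $\gamma<1$ such that, for $B\ge2$,
\begin{equation}\label{eq:affine}
\#\{x\in\Upsilon\cap\Z^n:|x|\le B\}\ll_{F,\Upsilon}B^{n-d-1/2}(\log B)^\gamma.
\end{equation}
\end{cor}

\begin{theorem}\label{thm:proj}
Suppose $F=F_0$ and $\sigma\ge100$. The number of points of height at most $B$ in a thin set $\Upsilon\subset V(\Q)$ is
\begin{equation}\label{eq:proj}
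\ll_{F,\Upsilon}B^{n-d-1+18/\sigma}.
\end{equation}
\end{theorem}

The exponent of $B$ in \eqref{eq:affine} is optimal for every such $d$ and $n$. The exponent in \eqref{eq:proj} cannot be reduced below $n-d-1$ if $V(\Q)\neq\emptyset$. Both facts are shown in Section \ref{sec:lower}. Thus Theorem \ref{thm:proj} is optimal in the limit $n\to\infty$, but it does not reach Serre's exponent for any fixed $n$. For quadrics with $n\ge400$ it replaces the saving $\delta<1/2$ of Theorem \ref{thm:BL} by $1-72/n$. The numerical constants have not been optimized.

We work with the dual form of the sieve, so we must sum over $X(\Z)$ a product of two functions with periods $q_1$ and $q_2$. On the minor arcs both functions are removed by differencing along their periods, as in Heath-Brown's $q$-analogue of van der Corput's method \cite{HB1}. On the major arcs, Poisson summation leaves a short sum of Fourier coefficients. For Theorem \ref{thm:sieve} these lie on few lines, and a restriction estimate controls them.

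For Theorem \ref{thm:proj} the functions are homogeneous and the moduli are products of many small primes. The large Fourier coefficients then lie on varieties of small dimension. We handle these by a recursion which bounds certain norms in terms of their own values at a shorter dual length. That device goes back to Heath-Brown \cite{HB2}; see Young \cite{Y1} for an automorphic version and \cite{Y2} for a large sieve for rational numbers.

\section{Preliminaries}
We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance to $\Z$, and $\E$ for an average. From now on $\sigma\ge100$ and $B$ is large.

\subsection{Thin sets modulo primes}
\begin{lemma}\label{lem:serre}
Let $W$ be a geometrically integral variety over $\Q$. Let $\pi:Y\to W$ be the inclusion of a proper closed subset, or a finite surjection of degree at least $2$ with $Y$ geometrically integral. Fix models over some $\Z[1/N]$. Then there are $c>0$ and a Galois number field $K$ such that $|\pi(Y(\F_p))|\le(1-c)|W(\F_p)|$ for all large $p$ which split completely in $K$.
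\end{lemma}

This is the Lang--Weil bound in the first case and \cite[Theorem 3.6.2]{Se2} in the second. By normalizing $W$ in the function field of a cover, one sees that each thin set lies in finitely many sets $\pi(Y(\Q))$ of this kind. Since $\pi$ is finite, an integral point of $W$ lying in $\pi(Y(\Q))$ reduces into $\pi(Y(\F_p))$ for all large $p$.

\subsection{Differencing}
For $D,T\ge1$ put
\[
\M_D(T)=\{\alpha\in\R/\Z:\ \|rD\alpha\|\le TDB^{-d}\text{ for some integer }1\le r\le T\}.
\]
This set has measure at most $2T^2DB^{-d}$.

\begin{lemma}\label{lem:weyl}
Let $\Phi$ be an integral form of degree $d$ in $m$ variables such that $\{\nabla\Phi=0\}\subset\mathbb A^m$ has codimension at least $(d-1)2^d\rho$. Let $w\in C_c^\infty(\R^m)$, let $G$ be a real polynomial of degree less than $d$, and let $f_1,f_2$ be functions on $\Z^m$, bounded by $1$ and periodic modulo $q_1,q_2\le Q\le B$ respectively. If $1\le T\le(B/Q)^{d-1}$ and $\alpha\notin\M_{q_1q_2}(T)$, then
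\[
S(\alpha):=\sum_{x\in\Z^m}w(x/B)f_1(x)f_2(x)e(\alpha\Phi(x)+G(x))\ll_{\Phi,w}B^mT^{-\rho}.
\]
\end{lemma}

\begin{proof}
We may assume that $T$ is large and $q_1\ge q_2$. Put $q_3=\dots=q_d=1$, $N_i=\lceil B/q_i\rceil$ and $\beta=q_1q_2\alpha$. Let $M$ be the symmetric multilinear form with $M(x,\dots,x)=d!\,\Phi(x)$.

Replace $x$ by $x+\sum q_ih_i$ and average over integer vectors $h_i\in[1,N_i]^m$. Only $|x|\ll B$ contributes. Fix $x$ and write $w$ as a Fourier integral. As $f_i$ does not depend on $h_i$, the summand is now $e(\beta M(h_1,\dots,h_d))$ times bounded factors, each independent of at least one $h_i$. After $d$ applications of Cauchy's inequality,
\[
|B^{-m}S(\alpha)|^{2^d}\ll\E_{h_i,h_i'}e\big(\beta M(h_1-h_1',\dots,h_d-h_d')\big).
\]
For $k=(k_1,\dots,k_{d-1})$ let $M_j(k)$ be the coefficients of the linear form $M(k,\cdot)$. Summing over $h_d,h_d'$ bounds the right side by
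\[
\ll(N_1\cdots N_{d-1})^{-m}\sum_{|k_i|<N_i}\prod_{j\le m}\min\big(1,(N_d\|\beta M_j(k)\|)^{-2}\big).
\]
Sort $k_1$ by its orthant and by the cube of side $1/N_d$ containing $(\beta M_j(k))_j$ modulo $1$, and take differences within each class. This shows that the last sum is
\[
\ll\#\{k:|k_i|<N_i,\ \|\beta M_j(k)\|<1/N_d\text{ for all }j\}.
\]

Davenport's shrinking lemma \cite[Lemma 12.6]{Da} says that, for a symmetric system of real linear forms $L_j$ and for $1<Z\le N\le1/\eta$,
\[
\#\{|k|<N:\|L_j(k)\|<\eta\}\ll(N/Z)^m\,\#\{|k|<Z:\|L_j(k)\|<\eta Z/N\}.
\]
Apply it to $k_1,\dots,k_{d-1}$ in turn, with $Z=cT^{1/(d-1)}$ and $c$ small. We obtain
\[
|B^{-m}S(\alpha)|^{2^d}\ll Z^{-(d-1)m}\,\#\{k:|k_i|<Z,\ \|\beta M_j(k)\|<Tq_1q_2B^{-d}\text{ for all }j\}.
\]
Here $|M_j(k)|\le T$, so the hypothesis on $\alpha$ forces $M_j(k)=0$ for all $j$. These equations define a cone which meets the diagonal in $\{\nabla\Phi=0\}$. Its codimension is therefore at least $(d-1)2^d\rho$, and the right side is $O(Z^{-(d-1)2^d\rho})$.
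\end{proof}

The bound is uniform in $G$, which may thus depend on $\alpha$. For $\rho\ge3$ and $1\le T\le(B/Q)^{d-1}$, a dyadic decomposition gives
\begin{equation}\label{eq:minor}
\int_{\alpha\notin\M_{q_1q_2}(T)}|S(\alpha)|\,d\alpha\ll B^{m-d}\big(Q^2T^{2-\rho}+B^d(Q/B)^{(d-1)\rho}\big).
\end{equation}
Fix $w\in C_c^\infty(\R^n)$ with $w\ge0$, and $w\ge1$ on $[-1,1]^n$. Define
\[
I(\gamma,y)=\int_{\R^n}w(t)e\big(\gamma B^{-d}F(Bt)-y\cdot t\big)\,dt.
\]

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $(a,s)=1$, $s_0\mid s$, $h\in\Z^n$, and $f$ is periodic modulo $s_0$ with $|f|\le1$, then $\E_{x\bmod s}f(x)e((aF(x)+h\cdot x)/s)\ll(s/s_0)^{-\sigma}$.
\item We have $I(\gamma,y)\ll(1+|\gamma|+|y|)^{-\sigma}$. Moreover $I(\gamma,y)\ll_A|y|^{-A}$ for every $A$ when $|y|\ge C(1+|\gamma|)$, with $C$ a suitable constant.
\item If $\Phi$ is as in Lemma \ref{lem:weyl} with $\rho\ge3$, an integral polynomial with leading form $\Phi$ has $O_\Phi(B^{m-d})$ integer zeros with $|x|\le B$.
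\end{enumerate}
\end{lemma}

\begin{proof}
For (1), assume $s/s_0\ge2$. Apply Lemma \ref{lem:weyl} with $\alpha=a/s$, $(q_1,q_2)=(s_0,1)$ and $T=s/(2s_0)$, and let the box size tend to infinity. For (2), use a box of size $B'\to\infty$, with $q_1=q_2=1$, $\alpha=\gamma/B'^d$ and $T=|\gamma|/2$. The Riemann sums give $I\ll(1+|\gamma|)^{-\sigma}$, and the rest is integration by parts. Part (3) follows from \eqref{eq:minor} with $Q=T=1$, since $\M_1(1)$ has measure $O(B^{-d})$.
\end{proof}

\subsection{Restriction estimates}
Let $p_0$ be large in terms of $F_0$. Let $\kappa$ be a finite field with $z$ elements and characteristic at least $p_0$, and let $\psi$ be a nontrivial additive character. A polynomial over $\kappa$ of degree $d$ with nonsingular leading form has complete exponential sum at most $(d-1)^nz^{n/2}$ \cite[Th\'eor\`eme 8.4]{De1}. Detecting $F=0$ by characters gives
\begin{equation}\label{eq:deligne}
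\nu_\kappa(h):=z^{1-n}\sum_{x\in X(\kappa)}\psi(h\cdot x)=1_{h=0}+O(z^{1-n/2}).
\end{equation}
We write $\nu_p$ when $\kappa=\F_p$ and $\psi=e(\cdot/p)$. In any Hilbert space one has Bombieri's inequality (see \cite{Mo})
\begin{equation}\label{eq:bombieri}
\sum_a|\langle f,e_a\rangle|^2\le\|f\|^2\max_a\sum_b|\langle e_a,e_b\rangle|.
\end{equation}
As in the Stein--Tomas argument over finite fields \cite{MT}, it follows that for $|f|\le1$ and $\mathcal S\subset\kappa^n$,
\begin{equation}\label{eq:ST}
\sum_{h\in\mathcal S}\Big|z^{1-n}\sum_{x\in X(\kappa)}f(x)\psi(h\cdot x)\Big|^2\ll1+|\mathcal S|z^{1-n/2}.
\end{equation}

Call a collection of real functions $f_p$ on $\F_p^n$, indexed by some primes $p\ge p_0$, \emph{admissible} if $f_p$ is supported on $X(\F_p)$ and
\[
\sum_xf_p(x)=0,\qquad p^{1-n}\sum_xf_p(x)^2\le1,\qquad|f_p|\le p.
\]
For a squarefree product $q$ of these primes put
\[
f_q=\prod_{p\mid q}f_p,\qquad u_q(h)=q^{1-n}\sum_{x\bmod q}f_q(x)e(h\cdot x/q)=\prod_{p\mid q}u_p\big(\overline{q/p}\,h\big).
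\]
Note that $u_p(0)=0$.

\begin{lemma}\label{lem:lines}
If $(f_p)$ is admissible, $H\ge1$ and $m\ge H^5$, then
\[
\sum_{\substack{v\in\Z^n\text{ primitive}\\|v|\le H}}\ \sum_{t\in(\Z/m\Z)^\times}|u_m(tv)|^2\ll1.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:bombieri} and the Chinese remainder theorem, the sum is at most
\[
\max_{v,t}\sum_{v'}\prod_{p\mid m}\sum_{t'\in\F_p^\times}|\nu_p(tv-t'v')|.
\]
By \eqref{eq:deligne}, the factor at $p$ is at most $p^{-n/3}$ if $v,v'$ are linearly independent modulo $p$, and at most $1+p^{-n/3}$ otherwise. If $v'\ne\pm v$, the primes of the second kind all divide a nonzero minor of size at most $2H^2$. The total is therefore $\ll1+H^n(m/H^2)^{-n/3}\ll1$.
\end{proof}

\section{Poisson summation}
Let $(f_p)$ be admissible, and put
\[
N(q_1,q_2)=\sum_{x\in X(\Z)}w(x/B)f_{q_1}(x)f_{q_2}(x).
\]
Write $g=(q_1,q_2)$ and $q=q_1q_2/g$. Given $r\ge1$, write $q_i=gr_im_i$ with $r_i=(q_i/g,r)$, and let $t_i$ be the inverse of $qr/m_i$ modulo $m_i$.

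\begin{prop}\label{prop:poisson}
Let $q_1,q_2\le Q$, and suppose that $g=1$ or $Q^2\le B$. Suppose also that $B^\varepsilon\le T\le B/Q$ and $2T^4Q^2<B^d$. Then
\begin{equation}\label{eq:dual}
\frac{|N(q_1,q_2)|}{B^{n-d}}\ll_\varepsilon\sum_{r\le T^2}r^{4-\sigma}\sum_{|h|\le qT^{5/2}/B}\frac{|u_{m_1}(t_1h)u_{m_2}(t_2h)|}{(1+B|h|/(qr))^2}+\|f_{q_1}\|_\infty\|f_{q_2}\|_\infty\mathcal E,
\end{equation}
where $\mathcal E=Q^2T^{2-\sigma}+B^d(Q/B)^{(d-1)\sigma}$.
\end{prop}

\begin{proof}
We have $N(q_1,q_2)=\int_0^1S(\alpha)\,d\alpha$, where $S(\alpha)=\sum_xw(x/B)f_{q_1}(x)f_{q_2}(x)e(\alpha F(x))$. We take $\M_q(T^2)$ as the major arcs.

The complement of $\M_{q_1q_2}(T)$ is covered by \eqref{eq:minor}. Since $\M_{q_1q_2}(T)\subset\M_q(gT)$, the set $\M_{q_1q_2}(T)\setminus\M_q(T^2)$ is empty unless $g>T$. In that case $T<g\le B/q$, so Lemma \ref{lem:weyl} with the periods $(q,1)$ saves $T^{-\sigma}$ on this set. Its measure is $O(T^2Q^2B^{-d})$, so its contribution is acceptable.

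The set $\M_q(T^2)$ is the union of the arcs $|\alpha-a/s|\le T^2/(rB^d)$, where $(a,s)=1$ and $r=s/(s,q)\le T^2$. Two centers differ by at least $1/(qrr')$, so the arcs are disjoint. Fix $r$ and put $r_0=(q,r)$. The corresponding denominators are $s=rr_0s'$ with $s'\mid q/r_0$, and their Ramanujan sums add up to
\[
\sum_{s'\mid q/r_0}c_{rr_0s'}(F(x))=c_{rr_0}(F(x))\,\frac q{r_0}\,1_{(q/r_0)\mid F(x)}.
\]
Poisson summation modulo $qr$ now shows that the major arcs contribute
\[
B^{n-d}\sum_{r\le T^2}\sum_{h\in\Z^n}C(r,h)\int_{|\gamma|\le T^2/r}I\Big(\gamma,\frac{Bh}{qr}\Big)d\gamma,
\]
where
\[
C(r,h)=\E_{x\bmod qr}f_{q_1}(x)f_{q_2}(x)\,c_{rr_0}(F(x))\frac q{r_0}1_{(q/r_0)\mid F(x)}\,e\Big(\frac{h\cdot x}{qr}\Big).
\]
Factor this average over the coprime moduli $rr_0$, $g/(g,r)$, $m_1$ and $m_2$. By Lemma \ref{lem:local}(1) and $|f_p|\le p$, the first factor is $\ll rr_0\cdot r_0^2\cdot r^{-\sigma}\le r^{4-\sigma}$. The second is at most $1$ in absolute value, by the bound on $\sum f_p^2$. The last two are $u_{m_i}(t_ih)$.

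If $|h|>qT^{5/2}/B$, then $B|h|/(qr)\ge T^{1/2}\max(1,|\gamma|)$. These terms are negligible by Lemma \ref{lem:local}(2), and the same lemma bounds the integral in the remaining terms.
\end{proof}

\section{The large sieve}
\begin{prop}\label{prop:LS}
Let $(f_p)$ be admissible and $Q=B^{1/2}$. For any real numbers $b_q$,
\[
\sum_{x\in X(\Z)}w(x/B)\Big(\sum_{q\le Q}b_qf_q(x)\Big)^2\ll B^{n-d}\sum_{q\le Q}b_q^2.
\]
\end{prop}

\begin{proof}
Normalize so that $\sum b_q^2=1$. Expand the square and use \eqref{eq:dual} with $T=Q^{1/18}$. Put $H=T^{5/2}$, so that $H\le Q^{1/7}$. The error terms contribute $O(Q^3\mathcal E)=O(1)$.

A term with $h=0$ vanishes unless $m_1=m_2=1$. In that case $r$ and either one of $q_1,q_2$ determine the other in at most $r^2$ ways. These terms contribute $\ll\sum_rr^{6-\sigma}\ll1$.

Now let $h\ne0$. We have $q/B\le q_1/(gQ)$. By symmetry and the inequality $2|ab|\le a^2+b^2$, it is enough to show for each fixed $q_1$ that
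\begin{equation}\label{eq:row}
\sum_{r\le T^2}r^{4-\sigma}\sum_{q_2\le Q}\ \sum_{0<|h|\le Hq_1/(gQ)}|u_{m_1}(t_1h)|^2\Big(\frac{q_1r}{gQ|h|}\Big)^2\ll1.
\end{equation}
In this sum $|h|\le H$ and $q_1/g\ge Q/H$. Hence $m_1\ge Q/(HT^2)\ge H^5$.

Fix $r$, $g$ and $r_2$; this fixes $r_1$ and $m_1$. Write $h=jv$ with $j\ge1$ and $v$ primitive. We may assume $(j,m_1)=1$, as the term vanishes otherwise. As $m_2\le Q/g$ varies, the residue $t_1j=j\,\overline{rgr_1r_2m_2}$ takes each value in $(\Z/m_1\Z)^\times$ at most
\[
1+\frac Q{gm_1}\le\frac{2rQ}{q_1}
\]
times. There are at most $r$ choices of $r_2$. By Lemma \ref{lem:lines}, the left side of \eqref{eq:row} is therefore
\[
\ll\frac{q_1}Q\sum_{r,g,j\ge1}r^{8-\sigma}g^{-2}j^{-2}\ll1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
Discard the primes with $p<p_0$ or $\omega_p<p^{-2}$. This changes $L=L(B^{1/2})$ by a bounded factor. For the other primes $a_p=\omega_p/(1-\omega_p)$ lies in $[p^{-2},p^2]$. Let $\omega_p^*\ge\omega_p$ be the exact proportion of $X(\F_p)$ omitted by $A$, and put $\theta_p=\min(1,\nu_p(0)^{-1/2})$. Then $\prod\theta_p\gg1$ by \eqref{eq:deligne}.

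We use Selberg's weights. Let $f_p$ equal $\theta_p\sqrt{a_p}$ on the image of $A$, and $-\theta_p\sqrt{a_p}(1-\omega_p^*)/\omega_p^*$ on the rest of $X(\F_p)$. These functions are admissible. With $b_q=\prod_{p\mid q}\sqrt{a_p}$ we have $\sum b_q^2=L$, and $\sum b_qf_q(x)\gg L$ for $x\in A$. Proposition \ref{prop:LS} gives $|A|L^2\ll B^{n-d}L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:affine}]
Since $F_0$ is absolutely irreducible, $X$ is geometrically integral. We may assume $\Upsilon=\pi(Y(\Q))$ as in Lemma \ref{lem:serre}. Then we can take $\omega_p$ to be a positive constant for the large primes which split completely in $K$. As in \cite[Chapter 13]{Se1}, this gives $L(Q)\gg Q(\log Q)^{-\gamma}$ for some $\gamma<1$.
\end{proof}

\section{Norms of homogeneous functions and a recursion}
A function on $(\Z/q\Z)^m$ is \emph{homogeneous} if it is invariant under multiplication by $(\Z/q\Z)^\times$. Its Fourier transform is homogeneous too, so the inverses produced by the Chinese remainder theorem disappear.

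We will twice use the following consequence of Chebyshev's inequality. Let $\cP$ be a large finite set, and suppose that $a_p\ll1$ and $|\sum_{p\in\cP}a_p|\gg|\cP|$. Then, averaging over all partitions of $\cP$ into $k$ labelled parts,
\begin{equation}\label{eq:partition}
\E\prod_{i\le k}\Big|\sum_{p\in\cP_i}a_p\Big|^2\gg_k|\cP|^{2k}.
\end{equation}

\begin{prop}\label{prop:recursion}
Fix $m\ge2$, $k\ge1$ and $c>0$. Let $\cP$ be a set of at least $cP/\log P$ primes in $(P,2P]$, none dividing $q$. For $p\in\cP$ let $f_p:\F_p^m\to[-1,1]$ be homogeneous with mean zero, and put
\[
E=\Big\{x\in\Z^m:\Big|\sum_{p\in\cP}f_p(x)\Big|\ge c|\cP|\Big\}.
\]
Let $\phi\ge0$ be homogeneous on $(\Z/q\Z)^m$, with total sum $\|\phi\|_1$. Then, with $Z=P^{k+1}$,
\[
\sum_{x\in E,\ |x|\le qZ}\phi(x)\ll_{m,k,c}Z^{m-1}P^m\|\phi\|_1.
\]
\end{prop}

\begin{proof}
Put $f_p^+=f_p$ and $f_p^-(h)=p^{-m/2}\sum_xf_p(x)e(h\cdot x/p)$. These are real and homogeneous, have mean square at most $1$, and are Fourier transforms of one another. We have $f_p^-(0)=0$. For $h\ne0$, averaging over the nonzero multiples of $h$ gives
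\begin{equation}\label{eq:sup}
|f_p^-(h)|=\frac{p^{1-m/2}}{p-1}\Big|\sum_{h\cdot x=0}f_p(x)\Big|\le2p^{m/2-1}.
\end{equation}

For disjoint $\cP_1,\dots,\cP_k\subset\cP$ and complex $|c_p|\le1$, write
\[
\Pi_k^\pm(x)=\prod_{i\le k}\sum_{p\in\cP_i}c_pf_p^\pm(x).
\]
Taking the supremum over these choices, define for every $k\ge0$
\[
\Delta_k^\pm=P^{-(k+1)m-k}\sup\sum_{|x|\le P^{k+1}}|\Pi_k^\pm(x)|^2.
\]
We claim that, with an empty maximum read as zero,
\begin{equation}\label{eq:recursion}
\sum_{|x|\le qP^{k+1}}\phi(x)|\Pi_k^\pm(x)|^2\ll P^{(k+1)m+k}\|\phi\|_1\Big(1+P^{\pm(m-2)}\max_{0\le j\le k-2}\Delta_j^\mp\Big).
\end{equation}

To prove this, choose a Schwartz function $W\ge0$, with $W\ge1$ on $[-1,1]^m$ and $\widehat W$ supported in $|y|\le4^{-k}$. Majorize the sum using $W(x/(qP^{k+1}))$ and expand the square. This produces primes $p_i,p_i'\in\cP_i$. Fix the set $\mathcal I$ of indices with $p_i\ne p_i'$, and put
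\[
j=|\mathcal I|,\qquad D_0=\prod_{i\notin\mathcal I}p_i,\qquad D_1=\prod_{i\in\mathcal I}p_ip_i'.
\]
By Poisson summation modulo $qD_0D_1$, the sum over $x$ is
\[
P^{(k+1)m}\sum_{|h|\le P^{j-1}}\widehat W\Big(\frac{P^{k+1}h}{D_0D_1}\Big)A_{D_0}(h)\,D_1^{-m/2}\prod_{i\in\mathcal I}c_{p_i}\overline{c_{p_i'}}f_{p_i}^\mp(h)f_{p_i'}^\mp(h).
\]
Here $A_{D_0}(h)$ collects the Fourier coefficients of $\phi$ and of $|c_pf_p^\pm|^2$ for $p\mid D_0$. It is bounded by $\|\phi\|_1$, and by homogeneity it does not depend on $D_1$.

We separate the primes dividing $D_1$ by Fourier inversion in $\log(D_1/P^{2j})$, which lies in a bounded interval (compare \cite[Section 2.2]{Y1}). The resulting transform is $O((1+\xi^2)^{-1})$ uniformly in $h$ and $D_0$, and the coefficients $c_p$ are only twisted by phases. To remove the conditions $p_i\ne p_i'$, use $1_{p\ne p'}=4\,\E\,1_{p\in\mathcal A}1_{p'\notin\mathcal A}$ for a uniformly random subset $\mathcal A\subset\cP$. There are $O(P^{k-j})$ values of $D_0$. By Cauchy's inequality in $h$, the set $\mathcal I$ therefore contributes
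\[
\ll P^{(k+1)m+k}\|\phi\|_1\cdot P^{-j(m+1)}\sup\sum_{|h|\le P^{j-1}}|\Pi_j^\mp(h)|^2.
\]
The factor after the dot is $O(1)$ for $j\le1$, by \eqref{eq:sup}. For $j\ge2$, estimate two of the factors of $\Pi_j^\mp$ trivially. This bounds it by
\[
\ll P^{-j(m+1)}\big(P\max_p\|f_p^\mp\|_\infty\big)^4P^{(j-1)m+j-2}\Delta_{j-2}^\mp\ll P^{\pm(m-2)}\Delta_{j-2}^\mp,
\]
which proves \eqref{eq:recursion}.

Taking $q=1$ and using induction on $k$, we find $\Delta_k^+\ll P^{m-2}$ and $\Delta_k^-\ll1$. Insert the latter bound in \eqref{eq:recursion} for general $q$, with $c_p=1$, and average over partitions using \eqref{eq:partition}. The sum in the proposition is then
\[
\ll Z^mP^{k+m-2}(P/\log P)^{-2k}\|\phi\|_1\ll Z^{m-1}P^m\|\phi\|_1.\qedhere
\]
\end{proof}

We need a version of Salberger's dimension growth bound \cite{Sa} with congruence weights.

\begin{cor}\label{cor:growth}
Let $S\subset\PP^{n-1}$ be a geometrically integral closed subvariety over $\Q$, of dimension $j-1\ge1$ and degree at least $2$. Let $q$ have at most $k$ prime factors, and let $\phi\ge0$ be homogeneous on $(\Z/q\Z)^n$. Then for $Z\ge1$,
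\[
\sum_{\substack{0<|h|\le qZ\\ [h]\in S(\Q)}}\phi(h)\ll_{S,k,\varepsilon}Z^{j-1+\varepsilon}\|\phi\|_1.
\]
\end{cor}

\begin{proof}
Choose a linear map $\varpi:\Z^n\to\Z^j$ inducing a finite morphism $S\to\PP^{j-1}$, necessarily of degree at least $2$. Each $y\in\Z^j$ has $O(1)$ preimages in the cone over $S$. The pushforward of $\phi$ to $(\Z/q\Z)^j$ is homogeneous and has the same total sum.

Let $f_p$ be the indicator of the cone over $\varpi(S(\F_p))$, origin included, minus its mean. For the primes of Lemma \ref{lem:serre} we have $f_p(\varpi h)\gg1$ whenever $[h]\in S(\Q)$. By Chebotarev's theorem there are $\gg P/\log P$ such primes in $(P,2P]$ not dividing $q$, once $P$ is large. Apply Proposition \ref{prop:recursion} with $P^{k'+1}\asymp Z$ and $k'$ large in terms of $\varepsilon$. The case of bounded $Z$ is trivial.
\end{proof}

\section{Stratification}\label{sec:strata}
In this section and the next, $F=F_0$. Fix $\pi:Y\to V$ as in Lemma \ref{lem:serre}. For a finite field $\kappa$ with $z$ elements, let $\Omega_\kappa\subset X(\kappa)$ be the cone over $\pi(Y(\kappa))$, origin included. Put
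\[
\tau_\kappa(h)=z^{1-n}\sum_{x\in\Omega_\kappa}\psi(h\cdot x)=z^{1-n}\Big(1+\sum_{\xi\in\pi(Y(\kappa))}(z\,1_{h\cdot\xi=0}-1)\Big).
\]
For $h\ne0$ this depends only on $[h]\in\PP^{n-1}(\kappa)$.

The next lemma is a stratification of the kind proved by Fouvry and Katz \cite{FK} and applied to thin sets in \cite{BPW1}. Following an idea of Xu \cite{Xu}, we deduce it from a mean value estimate.

\begin{lemma}\label{lem:strata}
For some $N$, there is a partition of $\PP^{n-1}_{\Z[1/N]}$ into finitely many smooth integral locally closed subschemes with the following property. If a stratum $S$ has relative dimension $j-1$, then
\[
\tau_{\F_p}(h)\ll_\pi p^{-\frac12\min(j,\,n/2-1)}\qquad(p\nmid N,\ [h]\in S(\F_p)).
\]
\end{lemma}

\begin{proof}
The number of $\kappa$-points in a fiber of $\pi$ is bounded. The indicator of $\pi(Y(\kappa))$ is therefore a fixed rational polynomial in this number, and its powers count points on fiber products of $Y$ over $V$. By the Grothendieck trace formula, $\tau_\kappa$ is a fixed rational linear combination of trace functions of finitely many constructible $\ell$-adic sheaves on $\PP^{n-1}_{\Z[1/N]}$. These are Tate twists of higher direct images with compact support, so they are mixed in each characteristic \cite[3.3.1]{De2}. After enlarging $N$, choose a partition as in the statement on whose strata they are all lisse.

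Fix $p\nmid N$ and a connected component $S'$ of $S_{\F_p}$. On $S'$, pass to irreducible constituents, which are pure by \cite[3.4.1]{De2}, and collect isomorphic ones. We get $\tau=\sum c_at_a$, where the $t_a$ are the trace functions of distinct irreducible sheaves $\mathcal F_a$, each $c_a\ne0$, and $\sum|c_a|\operatorname{rank}\mathcal F_a\ll1$ uniformly in $p$. We may assume the sum is nonempty. If $-\rho$ is the largest weight which occurs, then $\tau_{\F_p}\ll p^{-\rho/2}$ on $S'(\F_p)$.

It remains to bound $\rho$ from below. Take $\kappa=\F_z$ with $z=p^i$. The trace formula and \cite[3.3.1]{De2} show that
\[
z^{\rho-j+1}\sum_{[h]\in S'(\kappa)}|\tau_\kappa(h)|^2
\]
equals, up to $o(1)$, a finite linear combination of $i$-th powers of numbers of modulus $1$. These come from the top cohomology of the sheaves $\mathcal F_a\otimes\mathcal F_b^\vee$ with $\mathcal F_a,\mathcal F_b$ of weight $-\rho$. By Schur's lemma, the mean value over $i$ is the sum of $c_a^2$ over the constituents of that weight, which is positive. For infinitely many $z$, the sum of $|\tau_\kappa|^2$ over the cone on $S'(\kappa)$ is thus $\gg z^{j-\rho}$. By \eqref{eq:ST} it is $\ll1+z^{j+1-n/2}$. Hence $\rho\ge\min(j,n/2-1)$.
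\end{proof}

Put $J=\lfloor n/4\rfloor$, so $J\ge\sigma-1$. Call a stratum with $j\le J$ \emph{linear} if its closure over $\Q$ is a linear space, and \emph{curved} otherwise. On $X(\F_p)$ let $f_p^0$ be the indicator of $\Omega_{\F_p}$ minus its mean, and let $u_p^0$ be its transform, normalized as before. By \eqref{eq:deligne}, $u_p^0(h)=\tau_{\F_p}(h)+O(p^{1-n/2})$ for $h\ne0$.

We now remove the linear strata. For a rational subspace $\Lambda$ of dimension at most $J$, define
\[
G_{p,\Lambda}(x)=\sum_{h\in\Lambda(\F_p)}u_p^0(h)e(-h\cdot x/p)=p^{1-n+\dim\Lambda}\sum_{\substack{y\in X(\F_p)\\y-x\perp\Lambda}}f_p^0(y).
\]
This is real and homogeneous, with mean zero on $\F_p^n$. For large $p$ we have $|G_{p,\Lambda}|\le\sum_{h\in\Lambda(\F_p)}|\nu_p(h)|\le2$.

Let $G_p$ be the corresponding Fourier sum over the union $\mathcal U$ of the subspaces spanned by the linear strata. By inclusion and exclusion, $G_p$ is a signed sum of the $G_{p,\Lambda}$ over a fixed finite list of $\Lambda$. On $X(\F_p)$ write
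\begin{equation}\label{eq:decomp}
f_p^0=G_p+\eta_p+Cf_p.
\end{equation}
Here the constant $\eta_p$ is chosen so that $f_p$ has mean zero, and $C$ is fixed so that $|f_p|\le1/2$. Extended by zero, the $f_p$ are homogeneous and admissible. From \eqref{eq:deligne} and $J+1-n/2\le-J/2$, we get
\[
\eta_p\ll p^{-J/2},\qquad Cu_p(h)=u_p^0(h)1_{h\notin\mathcal U}+O(p^{-J/2}).
\]

Say that $p$ is \emph{major} for $h$ if $h\not\equiv0\pmod p$ and $[h\bmod p]$ lies in a curved stratum, and \emph{minor} otherwise. Lemma \ref{lem:strata} gives
\begin{equation}\label{eq:sizes}
u_p(h)\ll
\begin{cases}
p^{-j/2}&\text{on a curved stratum of dimension }j-1,\\
p^{-J/2}&\text{if $p$ is minor for $h$.}
\end{cases}
\end{equation}
Let $\lambda_p(h)=|u_p(h)|$ if $p$ is major for $h$, let $\lambda_p(h)=0$ otherwise, and put $\lambda_q=\prod_{p\mid q}\lambda_p$. By \eqref{eq:sizes} and Parseval's identity respectively,
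\begin{equation}\label{eq:mass}
\sum_{h\bmod p}\lambda_p(h)^2\ll1,\qquad\sum_{h\bmod p}|u_p(h)|^2\ll p.
\end{equation}

\section{Completion of the proof}
We now prove Theorem \ref{thm:proj}, for which we may assume $\Upsilon=\pi(Y(\Q))$. Fix a large integer $k$, and define $P$, $Q$ and $T$ by
\[
Q=(2P)^k=B^{1-17/\sigma},\qquad T=B^{4/\sigma}.
\]
Let $\cP$ consist of the primes in $(P,2P]$ which split completely in the field of Lemma \ref{lem:serre}. Let $\mathcal D_t$ be the set of products of $t$ distinct members of $\cP$. Implied constants may depend on $k$, except that $O(n)$ in an exponent means at most an absolute multiple of $n$.

\subsection{The dual sum}
\begin{lemma}\label{lem:dualsum}
If $0\le t\le2k$ and $H\ll P^{t/2}B^{-3/\sigma}$, then
\[
\sum_{0<|h|\le H}\sum_{m\in\mathcal D_t}|u_m(h)|\ll P^{t/2+O(n)}.
\]
\end{lemma}

\begin{proof}
By homogeneity, $u_m(h)=\prod_{p\mid m}u_p(h)$. Let $s$ be the integer with $P^s\le B^{3/\sigma}<P^{s+1}$, so that $H\ll P^{t/2-s}$.

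First consider the terms in which at least $2s$ primes of $m$ are minor for $h$. By \eqref{eq:sizes}, the sum over $2s$ of these primes is
\[
\ll P^{2s(1-J/2)}\le P^JB^{-3(J-2)/\sigma}\le P^JB^{-2}.
\]
Divide the other $t-2s$ primes as evenly as possible into two products $q',q''$, and use $|u_{q'}u_{q''}|\le|u_{q'}|^2+|u_{q''}|^2$. For $q\in\{q',q''\}$ we have $H\ll qP$, so \eqref{eq:mass} gives $\sum_{|h|\le H}|u_q(h)|^2\ll P^nq$. These terms therefore contribute $\ll B^{-2}P^{3t/2+O(n)}$. This suffices because $P^t\le B^2$.

In the remaining terms the minor primes sum to $O(1)$. Call a major prime \emph{good} for $h$ if $[h]\in\PP^{n-1}(\Q)$ and $[h\bmod p]$ lie in the same stratum, and \emph{bad} otherwise. The bad primes divide the nonzero value at $h$ of a form, taken from a fixed finite list, which vanishes on the boundary of the stratum of $[h]$. So each $h$ has $O(1)$ bad primes in $\cP$.

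Suppose that $m$ has $a$ good and $b$ bad primes. Then $t-2s\le a+b\le t$, and so $H\ll P^{(a+b)/2}$. There are $O(1)$ possible products of bad primes. Splitting each one evenly as above, we bound their total contribution by
\[
\ll\sum_q\lambda_q(h)^2,\qquad q\in\mathcal D_{\lfloor b/2\rfloor}\cup\mathcal D_{\lceil b/2\rceil}.
\]
There are $O(P^{(b+1)/2})$ such $q$. For each of them $H\ll qP^{(a+1)/2}$, and $\lambda_q^2$ is homogeneous with total sum $O(1)$.

If $a=0$, the sum of $\lambda_q(h)^2$ over $|h|\le H$ is $O(P^n)$, and the total is $\ll P^{b/2+O(n)}$.

If $a>0$, then $[h]$ is a rational point of a curved stratum $S$, say of dimension $j-1$. As $S_\Q$ is smooth and connected and has a rational point, it is geometrically integral. Its closure is not linear, so $j\ge2$ and Corollary \ref{cor:growth} applies; we take $\varepsilon=1/k$. The good primes sum to $O(P^{a(1-j/2)})$ by \eqref{eq:sizes}. The total is therefore
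\[
\ll P^{a(1-j/2)}\cdot P^{b/2}\cdot P^{a(j-1)/2}\cdot P^{O(n)}=P^{(a+b)/2+O(n)}.\qedhere
\]
\end{proof}

\subsection{A moment bound on $X$}
We claim that for disjoint $\cP_1,\dots,\cP_k\subset\cP$,
\begin{equation}\label{eq:moment}
\sum_{x\in X(\Z)}w(x/B)\prod_{i\le k}\Big(\sum_{p\in\cP_i}f_p(x)\Big)^2\ll B^{n-d}P^{k+O(n)}.
\end{equation}
The $i$-th factor is nonnegative and at most $P+\sum_{p\ne p'\in\cP_i}f_p(x)f_{p'}(x)$. Multiplying out these majorants, it suffices to show for $0\le s\le k$ that
\begin{equation}\label{eq:pairs}
\sum_{\substack{q_1,q_2\in\mathcal D_s\\(q_1,q_2)=1}}|N(q_1,q_2)|\ll B^{n-d}P^{s+O(n)}.
\end{equation}

The hypotheses of Proposition \ref{prop:poisson} hold, and $\mathcal E\ll B^{-1}$. The error terms in \eqref{eq:dual} thus sum to $O(P^{2s}/B)=O(P^s)$. Each $q=q_1q_2$ arises $O(1)$ times. Fix $r\le T^2$ and $r_0=(q,r)$, and write $q=r_0m$ with $m=m_1m_2\in\mathcal D_t$. The frequency $h=0$ occurs only for $m=1$. Since $q\le Q^2$ and $q^{1/2}\ll TP^{t/2}$, the other frequencies satisfy
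\[
|h|\le\frac{qT^{5/2}}B\ll P^{t/2}\,\frac{QT^{7/2}}B=P^{t/2}B^{-3/\sigma}.
\]
By homogeneity the numerator in \eqref{eq:dual} is $|u_m(h)|$. Lemma \ref{lem:dualsum} bounds the sum over $h$ and $m$ by $P^{s+O(n)}$, as $t\le2s$. The sum of $r^{4-\sigma}$ over $r$ and $r_0\mid r$ converges. This proves \eqref{eq:pairs}, and hence \eqref{eq:moment}.

\subsection{Counting the thin set}
Let $x\in\Z^n$ be primitive, with $|x|\le B$ and $[x]\in\Upsilon$. Then $f_p^0(x)\gg1$ for every $p\in\cP$. By \eqref{eq:decomp}, either
\[
\Big|\sum_{p\in\cP}f_p(x)\Big|\gg|\cP|,\qquad\text{or}\qquad\Big|\sum_{p\in\cP}G_{p,\Lambda}(x)\Big|\gg|\cP|
\]
for one of finitely many subspaces $\Lambda$. By \eqref{eq:partition} and \eqref{eq:moment}, the number of $x$ of the first kind is
\[
\ll B^{n-d}P^{-k+O(n)}\ll B^{n-d-1+17/\sigma}P^{O(n)}.
\]

For the second kind, choose a surjective linear map $\varpi:\Z^n\to\Z^J$ whose rows span a space containing $\Lambda$. Then $G_{p,\Lambda}(x)$ is a bounded homogeneous function of $\varpi x\bmod p$, with mean zero. Apply Proposition \ref{prop:recursion} with $m=J$, $q=1$ and $B\ll Z\ll BP$. It leaves $O(B^{J-1}P^{2J})$ possible values of $\varpi x$.

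On a fiber of $\varpi$, the equation $F=0$ has leading form $F|_{\ker\varpi}$. At a singular point of this form, $\nabla F$ lies in the row space of $\varpi$. Since $F$ is nonsingular, $\nabla F:\mathbb A^n\to\mathbb A^n$ is a finite map. The singular locus therefore has dimension at most $J$, and so has codimension at least $n-2J\ge n/2$ in $\ker\varpi$. By Lemma \ref{lem:local}(3), each fiber contains $O(B^{n-J-d})$ of our points. Hence there are $O(B^{n-d-1}P^{2J})$ points of the second kind.

Since $P\le B^{1/k}$, taking $k$ large in terms of $n$ gives \eqref{eq:proj}. \qed

\section{Lower bounds}\label{sec:lower}
\begin{prop}
Suppose $\sigma\ge100$.
\begin{enumerate}
\item For $F=x_1^d+\dots+x_{n-1}^d-x_n^d$, some thin subset of $X(\Q)$ contains $\gg B^{n-d-1/2}$ integer points with $|x|\le B$.
\item For any nonsingular form $F$ with $V(\Q)\ne\emptyset$, some thin subset of $V(\Q)$ contains $\gg B^{n-d-1}$ points of height at most $B$.
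\end{enumerate}
\end{prop}

\begin{proof}
For (1), note that $x_1$ vanishes to order one along a divisor of $X$. The points where $x_1$ is a square therefore form a thin set. Choose a square $x_1\le B/4$ and an integer $x_n\in[B/2,B]$, which can be done in $\gg B^{3/2}$ ways. By the asymptotic formula in Waring's problem \cite{Da}, each number $x_n^d-x_1^d$ is a sum of $n-2$ positive $d$-th powers in $\gg B^{n-2-d}$ ways.

For (2), a general rational hyperplane through a rational point cuts out a smooth hypersurface with a rational point. Birch's theorem \cite{Bi} shows that it has $\gg B^{n-1-d}$ points of height at most $B$.
\end{proof}

\section{Remaining questions}
\begin{enumerate}
\item Can $18/\sigma$ in \eqref{eq:proj} be replaced by $\varepsilon$? Our argument needs the dual sum to be shorter than the square root of its modulus, which keeps $Q$ a small power below $B$.
\item Does Corollary \ref{cor:affine} hold throughout Birch's range $\sigma>1$? For quadrics this means five variables.
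\item Extend Theorem \ref{thm:sieve} to conditions modulo prime powers, which are allowed in \cite{BL}, and to number fields.
\end{enumerate}

\end{document}
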